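\documentclass[12pt]{article}
\usepackage[authoryear]{natbib}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{asp}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\title{\bf Frequency Domain Inference for High-Dimensional Time Series without Sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Available inference for the partial coherences of a $p$-dimensional time series of length $n$ requires either that $p$ is smaller than the number of frequencies being smoothed, or that the inverse spectral density matrix is sparse. We show that neither is needed. For nonlinear, non-Gaussian processes with polynomially decaying dependence, we construct an estimator that has the same Gaussian limit as in fixed dimension whenever $p\le n/\log^9 n$. It gives tests for all edges of the partial coherence graph, with control of the false discovery rate. The range of $p$ is optimal up to logarithms: once $p\ge n\log^4n$, no estimator converges at a polynomial rate. In that regime we determine the optimal error up to constants in its exponent. In particular, edges of fixed strength can be recovered without sparsity even when $p$ is a power of $n$ greater than one.
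\end{abstract}

\section{Introduction}

The partial coherence of two components of a stationary time series measures, at each frequency, the linear dependence left between them after all other components have been accounted for. It is a normalized entry of the inverse spectral density matrix, and its zeros define the graphical models of \citet{Dahl}. To decide which edges of such a model are present, one needs estimators whose distribution is known.

Suppose that $n$ observations of dimension $p$ are available and that the spectrum is estimated with truncation lag $M$. A smoothed periodogram averages about $n/M$ matrices of rank one. It cannot be inverted when $p$ exceeds this number, which is of order $n^{4/5}$ for the usual choice of $M$. The classical theory \citep{Bril} does not apply there, and the high-dimensional literature has treated $n/M$ as the sample size and compensated for it by sparsity. Rates for regularized estimators of the inverse are given by \citet{Fiec} and \citet{Wang}. \citet{KP} constructed de-biased estimators of partial coherence, derived their limit distribution and proposed a multiple test. They assume geometrically decaying dependence, column sums of the inverse of order at most $(n/M)^{3/8}$, and a pilot estimator that is accurate in the same norm. \citet{Deb} de-bias the complex graphical lasso for sparse Gaussian processes under an incoherence condition. Inference for the spectral density matrix itself needs no sparsity \citep{CJMS}, but it does not separate direct from indirect effects.

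Sparsity is difficult to verify, and unobserved components, sensor noise or linear mixing typically destroy it. This paper asks how large $p$ may be if no sparsity is assumed. We find that the critical dimension is $n$, and not $n/M$.
\begin{enumerate}
\item[(a)] If $p\le n/\log^9n$, partial coherences can be estimated with the rate and the limit distribution of the fixed-dimensional case, and all of them can be tested simultaneously (Theorems \ref{t.single}--\ref{t.tail}). Eight moments and polynomially decaying dependence suffice. The observed series may also be an unknown and arbitrarily ill-conditioned mixture of such a process (Corollary \ref{c.mix}).
\item[(b)] If $p\ge n\log^4n$, the best possible error lies between two bounds of the form $C\exp\{-c\log n/\log(p/n)\}$ (Theorems \ref{t.rate} and \ref{t.lower}). Polynomial rates are lost abruptly near $p=n$. Edges of fixed strength $\delta$ can nevertheless be recovered up to $p=n^{1+c/\log(1/\delta)}$, and this is sharp apart from the constant $c$.
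\end{enumerate}
To our knowledge, these are the first results on inference for unstructured partial coherences with $p$ larger than $n/M$. They complement the sparse methods, which remain the only route to fast rates when $p$ is much larger than $n$.

The closest earlier work concerns independent observations. \citet{CK} obtain asymptotic normality for functionals of a dense precision matrix when $p$ is nearly linear in $n$; see \citet{ABG} for a related result on stochastic gradient descent. Even if discrete Fourier transforms were exactly independent, such results would stop at $p\approx n/M$. \citet{KV} showed that $p^{1-1/\log(1/\delta)}$ observations, up to constants, are necessary and sufficient for estimating the explained variance of a well-conditioned regression to a fixed accuracy $\delta$. Result (b) is a counterpart for time series graphs that holds uniformly in $\delta$. Without a bound on the condition number, linearly many observations are needed \citep{Eld}.

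Several of our tools are known. Products of independent estimators are used for bias reduction by \citet{KL}, and the stochastic Neumann series appears in \citet{ABH}. Separate samples for two pilot estimators were proposed by \citet{NR}. Higher-order terms are truncated along hyperbolas in \citet{RLTV}, and self-normalized block sums are studied by \citet{CSWX}. The new element is a lag window that depends on a complex parameter. It lets all factors of the Neumann series share one budget of lags, so that the factor $M$ in the variance is paid only once.

Section \ref{s.est} introduces the estimator and Section \ref{s.test} the tests. Section \ref{s.impl} summarizes the computation. Section \ref{s.asy} contains the assumptions, the limit theory and the lower bound. All proofs are in the appendix.

{\bf Convention.} We write $|x|$ for the Euclidean norm, $\|A\|$ and $\|A\|_F$ for the spectral and Frobenius norms, $A^H$ for the conjugate transpose and $e_u$ for the $u$th unit vector. For a random scalar or vector, $\|Y\|_q=(E|Y|^q)^{1/q}$. The standard normal tail is $\bar\Phi$. Positive constants $c,C$ depend only on the constants in the assumptions and may change from line to line. The process may depend on $n$. Limits are taken as $n\to\infty$, uniformly over the processes considered, and inequalities are claimed for large $n$.

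\section{Estimation of Frequency Domain Parameters}\label{s.est}

Let
\begin{equation}\label{e.X}
X_t=R(\eps_t,\eps_{t-1},\ldots)\in\R^p,\qquad EX_t=0,
\end{equation}
with $R$ measurable and $\eps_t$ i.i.d. Put $\Gamma(h)=EX_{t+h}X_t^\top$ and
\[
f(\omega)=\sum_{h\in\mathbb Z}\Gamma(h)e^{-ih\omega},\qquad \Theta(\omega)=f(\omega)^{-1},\qquad
\rho_{u,v}=-\frac{\Theta_{u,v}}{\sqrt{\Theta_{u,u}\Theta_{v,v}}}\quad(u\ne v).
\]
Thus $\rho_{u,v}(\omega)$ is the complex partial coherence; the usual factor $2\pi$ in $f$ plays no role for it. The assumptions of Section \ref{s.asy} involve a smoothness index $\beta$ and a constant $K$, and they imply $\|f\|\le K^2$. We set $\eta=K^{-2}$.

\subsection{Estimation of the Inverse and of Partial Coherence}

We start from the series $\Theta=\eta\sum_{l\ge0}(I-\eta f)^l$. If each factor is replaced by an independent lag-window estimator, the inversion causes no bias. However, each additional factor multiplies the variance by about $pM/n$, so this alone does not go beyond $p=n/M$. The remedy is to sort the lags into dyadic levels and to keep only products whose levels have a small sum. A product of total level $j$ has size about $2^{-\beta j}$. Its estimator has variance about $2^j/n$ times a power of $p/n$, however $j$ is divided among the factors.

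Let
\[
N=\lceil\log n\rceil,\qquad k=\lceil\log\log n\rceil,\qquad M=2^Jk\le\sqrt n,
\]
where $J\ge0$ is an integer. The level of lag $h$ is $j(h)=0$ if $|h|\le k$, and $j(h)=j$ if $2^{j-1}k<|h|\le2^jk$. For an interval $\mathcal I$ of time points, a frequency $\omega$ and a complex $z$, define
\begin{equation}\label{e.Fhat}
\widehat F_{\mathcal I}(z)=\sum_{|h|\le M}\frac{z^{j(h)}e^{-ih\omega}}{|\mathcal I|-|h|}\sum_{t,t+h\in\mathcal I}X_{t+h}X_t^\top .
\end{equation}
Its mean is $F(z)=\sum_{|h|\le M}z^{j(h)}e^{-ih\omega}\Gamma(h)$. For $z=1$, (\ref{e.Fhat}) is the lag-window estimator with the uniform kernel. If $G(z)$ is a polynomial, $\cS G$ denotes the sum of its coefficients of $z^0,\ldots,z^J$.

Divide the sample into $B=N^4$ consecutive batches of length $\ell=\lfloor n/B\rfloor$. Fix an integer $1\le L\le N^2$ and let $g=\lfloor\ell/(10kL)\rfloor$. Each batch is divided into folds $\mathcal I_1,\ldots,\mathcal I_{2L+1}$, in this order, each preceded by an unused gap of length $g$. The first $2L$ folds have length $g$. The last one takes the rest of the batch and has length $(1-o(1))\ell$. Write $\widehat F_l=\widehat F_{\mathcal I_l}$. Starting from $A_0=A_0'=0$, compute for $l=1,\ldots,L$
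\begin{equation}\label{e.rec}
A_l=A_{l-1}(I-\eta\widehat F_l)+\eta I,\qquad A_l'=(I-\eta\widehat F_{L+l})A'_{l-1}+\eta I,
\end{equation}
and then
\begin{equation}\label{e.G}
\widehat G=A_L+A_L'-A_L\widehat F_{2L+1}A_L' .
\end{equation}
This is a matrix polynomial in $z$ of degree at most $(2L+1)J$. The estimator $\widehat\Theta^{[i]}(\omega)$ from batch $i$ is the Hermitian part of $\cS\widehat G$.

We combine the batches in two ways. For inference we use their mean $\widehat\Theta(\omega)$. For uniform error bounds we form $N$ groups of $N^3$ batches and let $\check\Theta(\omega)$ be the median of the group means, taken separately for the real and imaginary part of each entry. The estimators $\widehat\rho_{u,v}$ and $\check\rho_{u,v}$ are obtained by plugging in and projecting onto the unit disc. They are set to zero if an estimated diagonal entry is not positive.

\section{Testing}\label{s.test}

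\subsection{Testing a Single Hypothesis}

Let $\cW$ be a set of $d\le\sqrt n$ frequencies. Since $\rho_{u,v}$ is Lipschitz under our assumptions, such a grid represents a whole frequency band up to an error $O(n^{-1/2})$. For $\delta\in[0,1)$, consider the null hypothesis of \citet{KP},
\[
H_0^{(u,v)}:\quad \max_{\omega\in\cW}|\rho_{u,v}(\omega)|\le\delta .
\]
We call $\Theta_{u,u}(\omega)$, $\Re\Theta_{u,v}(\omega)$ and $\Im\Theta_{u,v}(\omega)$, $u\ne v$, the \emph{coordinates} of $\Theta$. For a coordinate $\theta$, let $\widehat\theta^{[i]}$ be its batch estimates, $\widehat\theta$ their mean and $\widehat s^{\,2}=B^{-1}\sum_i(\widehat\theta^{[i]}-\widehat\theta)^2$. With $(\theta_1,\ldots,\theta_4)=(\Theta_{u,u},\Theta_{v,v},\Re\Theta_{u,v},\Im\Theta_{u,v})$, the hypothesis states that this vector lies in
\[
\mathcal N_\delta=\{\vartheta\in\R^4:\ \vartheta_1,\vartheta_2>0,\ \vartheta_3^2+\vartheta_4^2\le\delta^2\vartheta_1\vartheta_2\}
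\]
at every $\omega\in\cW$. The test statistic and the p-value are
\[
T^{(u,v)}=\max_{\omega\in\cW}\ \inf_{\vartheta\in\mathcal N_\delta}\ \max_{j\le4}\frac{\sqrt B\,|\widehat\theta_j(\omega)-\vartheta_j|}{\widehat s_j(\omega)},
\qquad
\pi^{(u,v)}=\max\{n^{-3},\,8d\,\bar\Phi(T^{(u,v)})\},
\]
with $0/0=0$.

\begin{thm}\label{t.single}
Let Assumptions \ref{a.dep}--\ref{a.rate} of Section \ref{s.asy} hold and $\alpha\in(0,1)$.
\begin{enumerate}
\item[(i)] If $H_0^{(u,v)}$ is true, then $P(\pi^{(u,v)}\le\alpha)\le\alpha+o(1)$.
\item[(ii)] There is a constant $C$ such that $P(\pi^{(u,v)}=n^{-3})\to1$ whenever
\[
\max_{\omega\in\cW}|\rho_{u,v}(\omega)|\ge\delta+C\sqrt{M\log n/n}.
\]
\end{enumerate}
\end{thm}

The separation in (ii) does not involve $p$.

\subsection{Testing Multiple Hypotheses}

Let $\mathcal Q$ be any set of $q$ pairs $u<v$, for example all of them. Order the p-values as $\pi_{(1)}\le\cdots\le\pi_{(q)}$. Following \citet{BY}, reject the hypotheses with the $\widehat\jmath$ smallest p-values, where
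\begin{equation}\label{e.BY}
\widehat\jmath=\max\Big\{j:\ \pi_{(j)}\le\frac{j\alpha}{q\sum_{i\le q}1/i}\Big\},\qquad\max\emptyset=0 .
\end{equation}

\begin{thm}\label{t.mult}
Under Assumptions \ref{a.dep}--\ref{a.rate}, procedure (\ref{e.BY}) has false discovery rate at most $\alpha+o(1)$. Rejecting when $\pi^{(u,v)}\le\alpha/q$ has family-wise error rate at most $\alpha+o(1)$. Under either procedure, a pair satisfying the condition in Theorem \ref{t.single}(ii) is rejected with probability tending to one.
\end{thm}

No condition is placed on the number of true or false hypotheses, and no additional moments are needed as $q$ grows.

\section{Implementation Issues}\label{s.impl}

The procedure consists of the following steps.
\begin{enumerate}
\item[Step 1:] Choose $M$, $L$ and the grid $\cW$, and form the batches and folds.
\item[Step 2:] On each fold and for each $\omega\in\cW$, compute the $J+1$ coefficients of (\ref{e.Fhat}).
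\item[Step 3:] Carry out (\ref{e.rec}) and (\ref{e.G}), discarding all powers of $z$ above $J$. Add the remaining coefficients and take the Hermitian part.
\item[Step 4:] Compute the p-values from the $B$ batch estimates and apply (\ref{e.BY}).
\end{enumerate}
No matrix is inverted and no penalty has to be selected. The cost is polynomial in $n$ and $p$. Any valid upper bound may be used for $K$. The values of $B$, $k$ and $L$ were chosen to keep the proofs short, and the power of the logarithm has not been optimized. Our results are asymptotic, and we make no claim about finite sample performance with these values.

\section{Asymptotic Considerations}\label{s.asy}

Let $X_{r,\{0\}}$ be $X_r$ with $\eps_0$ replaced by an independent copy. We use the functional dependence measure of \citet{Wu} for one-dimensional projections,
\[
\delta_r=\sup_{a\in\mathbb C^p,\,|a|=1}\|a^H(X_r-X_{r,\{0\}})\|_8 .
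\]

\begin{asp}\label{a.dep}
$X_t$ has eight moments and $\sum_{r\ge0}(1+r)^\beta\delta_r\le K$, for constants $\beta\ge2$ and $K\ge1$.
\end{asp}

\begin{asp}\label{a.eig}
The smallest eigenvalue of $f(\omega)$ is at least $1/K$ for all $\omega$.
\end{asp}

Every process admitted by \citet{KP} satisfies both assumptions, for every $\beta$ and a suitable $K$. Assumption \ref{a.dep} also holds for $X_t=\sum_j\Psi_j\eps_{t-j}$ with dense matrices $\Psi_j$, provided that $\sum_j(1+j)^\beta\|\Psi_j\|$ is bounded and $\eps_t$ has independent centered components with bounded eighth moments. The next assumption is used for inference only.

\begin{asp}\label{a.rate}
$p=O(n/\log^9n)$, $L=kN$ and $M^{2\beta+1}/(n\log n)\to\infty$. Moreover, $\cW\subset[\omega_0,\pi-\omega_0]$ for a fixed $\omega_0>0$.
\end{asp}

The condition on $M$ is the usual undersmoothing. It is not linked to $p$.

\begin{thm}\label{t.clt}
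Under Assumptions \ref{a.dep}--\ref{a.rate}, for $u\ne v$ and $\omega\in\cW$,
\[
\sqrt{\frac nM}\;V^{-1/2}\begin{pmatrix}\Re(\widehat\rho_{u,v}(\omega)-\rho_{u,v}(\omega))\\ \Im(\widehat\rho_{u,v}(\omega)-\rho_{u,v}(\omega))\end{pmatrix}\overset d\to\mathcal N(0,I_2),
\]
where $V=(1-|\varrho|^2)(I_2-\varrho\varrho^\top)$ and $\varrho=(\Re\rho_{u,v}(\omega),\Im\rho_{u,v}(\omega))^\top$.
\end{thm}

This is the classical limit for the uniform kernel in fixed dimension, and it agrees with the formula that \citet{KP} obtain under sparsity. Multiple testing requires the approximation to hold far in the tails.

\begin{thm}\label{t.tail}
Under Assumptions \ref{a.dep}--\ref{a.rate} there are events $E_n$ with $P(E_n)\to1$ such that
\[
P\big(\{\sqrt B\,|\widehat\theta-\theta|/\widehat s\ge x\}\cap E_n\big)\le(1+o(1))\,2\bar\Phi(x),
\]
uniformly in $0\le x\le3\sqrt{\log n}$ and in all coordinates $\theta$ at frequencies in $\cW$.
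\end{thm}

We next consider estimation of all partial coherences at all frequencies, for arbitrary $p$. Take $M\asymp(n/\log n)^{1/(2\beta+1)}$. Compute $\check\rho$ at the frequencies $\pi j/\lfloor\sqrt n\rfloor$, $1\le j\le\sqrt n$, and extend it to $[0,\pi]$ by the nearest grid point. Let
\[
\mathrm{Err}=\max_{u\ne v}\sup_{\omega\in[0,\pi]}|\check\rho_{u,v}(\omega)-\rho_{u,v}(\omega)| .
\]

\begin{thm}\label{t.rate}
Under Assumptions \ref{a.dep} and \ref{a.eig}, the following hold with probability tending to one.
\begin{enumerate}
\item[(i)] If $p=O(n/\log^9n)$ and $L=kN$, then $\mathrm{Err}\le C(\log n/n)^{\beta/(2\beta+1)}$.
\item[(ii)] For any $p$, let $\lambda_n=p/n+\log n$ and $L=\lfloor\log n/(1200\log\lambda_n)\rfloor$, with $\check\rho=0$ if $L=0$. Then $\mathrm{Err}\le C\exp(-c\log n/\log\lambda_n)$.
\end{enumerate}
\end{thm}

The rate in (i) is the usual uniform rate for a bivariate series. The bound in (ii) cannot be improved except for its constants, even for a single pair and independent Gaussian observations.

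\begin{thm}\label{t.lower}
Let $K\ge12$, $p\ge n\log^4n$ and
\[
\delta^*=\frac1{27}\exp\Big(-\frac{5\log n}{\log(p/n)}\Big).
\]
Consider Gaussian white noise processes satisfying Assumptions \ref{a.dep} and \ref{a.eig}. For every test of $\rho_{1,2}\equiv0$ against $|\rho_{1,2}|\ge\delta^*$, the sum of the maximal error probabilities of the two kinds is at least $1-o(1)$.
\end{thm}

Since $\delta^*=n^{-o(1)}$, the range of $p$ in Theorems \ref{t.single}--\ref{t.tail} is optimal up to logarithms. We do not determine what happens between $n/\log^9n$ and $n\log^4n$.

For a fixed $\delta<1/27$, the last two theorems give the following. If $p\le n^{1+c/\log(1/\delta)}$, then with probability tending to one, thresholding $\sup_\omega|\check\rho_{u,v}|$ at $\delta/2$ selects every pair with $\sup_\omega|\rho_{u,v}|\ge\delta$ and no pair with $\sup_\omega|\rho_{u,v}|\le\delta/4$. If $p\ge n^{1+5/\log(1/(27\delta))}$, no method can do this.

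Finally, Assumption \ref{a.dep} bounds the largest eigenvalue of $f$. This excludes strong common factors and ill-conditioned mixing, such as volume conduction in EEG recordings. For $p$ below $n$, both can be allowed as long as they act instantaneously. Suppose that $X_t=HS_t$, where $S_t$ satisfies Assumptions \ref{a.dep} and \ref{a.eig} and $H$ is an unknown invertible real matrix. With $n_0=\lfloor n/N\rfloor$, choose measurably a matrix $W$ such that
\begin{equation}\label{e.W}
|x|\le\frac1{n_0}\sum_{t\le n_0}|x^\top WX_t|\le\kappa|x|\qquad\text{for all }x\in\R^p,
\end{equation}
with $\kappa$ at most twice its infimum; take $W=I$ if this is impossible. Apply Section \ref{s.est} to $WX_t$, $t>n_0$, with $K$ replaced by a larger constant depending only on $K$. Then replace each $\widehat\Theta^{[i]}$ by $W^\top\widehat\Theta^{[i]}W$.

\begin{corollary}\label{c.mix}
For this estimator, Theorem \ref{t.rate}(i) holds for the partial coherences of $X_t$, uniformly in $H$. So do Theorems \ref{t.single}--\ref{t.tail}, if Assumption \ref{a.rate} holds and $|\rho_{u,v}|\le1-1/K$ on $\cW$ for all $u\ne v$.
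\end{corollary}

We do not claim that $W$ can be computed in polynomial time.

\appendix
\section{Auxiliary Results}

Assumptions \ref{a.dep} and \ref{a.eig} hold throughout this section, and $a,b,a',b'$ are deterministic complex unit vectors. Let $\mathcal P_t=E(\cdot|\eps_j,j\le t)-E(\cdot|\eps_j,j<t)$. Then $X_t=\sum_{r\ge0}\mathcal P_{t-r}X_t$ and $\|a^H\mathcal P_{t-r}X_t\|_8\le\delta_r$. By orthogonality, $\|\Gamma(h)\|\le\sum_r\delta_r\delta_{r+|h|}$, so that
\begin{equation}\label{e.acf}
\sum_h\|\Gamma(h)\|\le K^2,\qquad\sum_h|h|^\beta\|\Gamma(h)\|\le K^2 .
\end{equation}
Hence the eigenvalues of $\Theta(\omega)$ lie in $[K^{-2},K]$, and $\Theta$ is Lipschitz in $\omega$.

\subsection{Moment bounds for lag-window estimators}

The first lemma is a version of a known inequality for quadratic forms; see \citet{LW}.

\begin{lem}\label{l.quad}
Let $U_t,V_t$ be centered complex scalar processes of the form (\ref{e.X}). Let $\delta^U_r,\delta^V_r$ be their dependence measures in $L^8$, with finite sums $D_U,D_V$, and put $d_r=D_V\delta_r^U+D_U\delta^V_r$. For an interval $\mathcal I$ and a sequence $w=(w_h)$, let $Q=\sum_{s,t\in\mathcal I}w_{s-t}U_sV_t$. Then
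\begin{align*}
\|Q-EQ\|_4&\le C|\mathcal I|^{1/2}|w|D_UD_V,\\
\|Q-E(Q\mid\eps_j,\ j\ge\min\mathcal I-g)\|_4&\le C|\mathcal I|^{1/2}|w|\sum_{r>g}d_r .
\end{align*}
\end{lem}

\begin{proof}
Burkholder's and Minkowski's inequalities give $\|\sum_iY_i\|_q^2\le C_q\sum_i\|Y_i\|_q^2$ for martingale differences $Y_i$ and $q\ge2$. Applying this to $\sum_tw_{s-t}\mathcal P_{t-r}V_t$ and summing over $r$, we get $\|\sum_{t\in\mathcal I}w_{s-t}V_t\|_8\le C|w|D_V$. The same holds for $U$.

Let the subscript $\{i\}$ indicate that $\eps_i$ is replaced by an independent copy. Then
\[
Q-Q_{\{i\}}=\sum_s(U_s-U_{s,\{i\}})\sum_tw_{s-t}V_t+\sum_t(V_t-V_{t,\{i\}})\sum_sw_{s-t}U_{s,\{i\}} .
\]
Thus $\|Q-Q_{\{i\}}\|_4\le C|w|\sum_{t\in\mathcal I}d_{t-i}$, where $d_r=0$ for $r<0$. For any $i_0$, the variable $Q-E(Q|\eps_j,j\ge i_0)$ is the sum over $i<i_0$ of the martingale differences $E(Q-Q_{\{i\}}|\eps_j,j\ge i)$. Its squared $L^4$ norm is therefore at most
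\[
C|w|^2\sum_{i<i_0}\Big(\sum_{t\in\mathcal I}d_{t-i}\Big)^2\le C|w|^2|\mathcal I|\Big(\sum_{r>\min\mathcal I-i_0}d_r\Big)^2 .
\]
Take $i_0=\max\mathcal I+1$ and $i_0=\min\mathcal I-g$.
\end{proof}

For each fold $\mathcal I$, recompute $X_t$, $t\in\mathcal I$, after replacing all $\eps_j$ with $j<\min\mathcal I-g$ by a fresh independent sequence. A tilde marks quantities computed from these coupled data. Each coupled fold has the law of the original one, and it is independent of all earlier folds, both original and coupled. In particular, the matrices $\widetilde\Theta^{[i]}$, $i\le B$, are i.i.d.

Put $\Xi_l(z)=\widetilde F_l(z)-F(z)=\sum_{j\le J}z^j\Xi_{l,j}$. Level $j$ contains at most $3\cdot2^jk$ lags, $J\le N$ and $M\le g/2$. Lemma \ref{l.quad} therefore gives
\begin{equation}\label{e.level}
\|a^H\Xi_{l,j}b\|_4\le C\sqrt{2^jk/|\mathcal I_l|}.
\end{equation}
On the circle $|z|=2^{-1/2}$ we have $\sum_{|h|\le M}|z|^{2j(h)}\le CkN$. So with $\sigma=C_1\sqrt{kN/g}$ and a suitable $C_1\ge1$, the same lemma gives, on that circle,
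\begin{equation}\label{e.sigma}
\|a^H\Xi_lb\|_4\le\sigma,\qquad\|\Xi_lb\|_4\vee\|a^H\Xi_l\|_4\le\sqrt p\,\sigma,\qquad
\big\|\,\|\widehat F_l-\widetilde F_l\|_F\big\|_4\le p\sigma g^{-2}.
\end{equation}
The last two bounds follow from the entrywise ones by Minkowski's inequality. For the last one we also used that $\widehat F_l$ and $\widetilde F_l$ have the same conditional mean given the innovations they share.

\begin{lem}\label{l.cov}
Let $\Xi=\Xi_{2L+1}(1)$ and $M\to\infty$. Uniformly in $\omega\in[\omega_0,\pi-\omega_0]$,
\[
E\big[(a^H\Xi b)(a'^H\Xi b')\big]=\frac{2M}\ell\big\{(a^Hfb')(a'^Hfb)+o(1)\big\}.
\]
\end{lem}

\begin{proof}
Let $X_t^{(m)}=E(X_t|\eps_{t-m+1},\ldots,\eps_t)$. Then
\begin{equation}\label{e.mdep}
\|a^H(X_t-X_t^{(m)})\|_8\le\sum_{r\ge m}\delta_r\le Km^{-2}.
\end{equation}
The dependence measures of $X^{(m)}$ sum to at most $K$, and those of $X-X^{(m)}$ to at most $3K/m$. By Lemma \ref{l.quad}, passing to $X^{(m)}$ changes $a^H\Xi b$ by at most $Cm^{-1}\sqrt{M/\ell}$ in $L^4$. It changes $f$ by at most $C/m$. It thus suffices to treat $X^{(m)}$ for fixed $m$.

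The expectation is then a sum over $s,t,s',t'\in\mathcal I_{2L+1}$ of
\[
w_{s-t}w_{s'-t'}E\big[(a^HX_sX_t^\top b-a^H\Gamma(s-t)b)(a'^HX_{s'}X_{t'}^\top b'-a'^H\Gamma(s'-t')b')\big],
\]
where $w_h=e^{-ih\omega}/(|\mathcal I_{2L+1}|-|h|)$ for $|h|\le M$ and $w_h=0$ otherwise. Each term splits into a fourth cumulant and two pairings. The cumulant vanishes unless all four indices are within $3m$ of each other, so it contributes $O(1/\ell)$. In the pairing of $s$ with $t'$ and $s'$ with $t$, fix $r=s-t'$ and $r'=s'-t$ in $(-m,m)$. The weights sum to $e^{-i(r+r')\omega}(2M/\ell)(1+o(1))$, and summing over $r,r'$ gives the main term. In the other pairing, fix $s'-s$ and $t'-t$. The weights sum to
\[
O\Big(\ell^{-1}\Big|\sum_{|h|\le M}e^{-2ih\omega}\Big|+\ell^{-1}+M^2\ell^{-2}\Big)=o(M/\ell).\qedhere
\]
\end{proof}

\subsection{Expansion of the batch estimator}

Define
\[
c_0=\frac1{2K^3},\qquad\mu=1-\frac{c_0}2+\sqrt p\,\sigma,\qquad\Lambda=\sum_{l=0}^{L-1}\mu^l,\qquad\epsilon_0=k^{-\beta}+e^{-c_0L}.
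\]
Let $\mathcal Z$ consist of $(2L+1)J+1$ equally spaced points on the circle $|z|=2^{-1/2}$. If $G$ is a polynomial of degree at most $(2L+1)J$, its $j$th coefficient is the average of $z^{-j}G(z)$ over $\mathcal Z$. Since $\sum_{j\le J}2^{j/2}\le4\sqrt{M/k}$,
\begin{equation}\label{e.S}
|a^H(\cS G)b|\le4\sqrt{M/k}\ \frac1{|\mathcal Z|}\sum_{z\in\mathcal Z}|a^HG(z)b| .
\end{equation}

\begin{lem}\label{l.exp}
At every frequency,
\[
\widetilde\Theta^{[i]}=\Theta+\mathcal B-\Theta\,\Xi_{2L+1}(1)\,\Theta+\mathcal E .
\]
Here $\mathcal B$ is deterministic with $\|\mathcal B\|\le C(M^{-\beta}+e^{-c_0L})$, and $\mathcal E$ is centered with
\[
\|a^H\mathcal Eb\|_4\le C\epsilon_0\sqrt{M/\ell}+C\sqrt{M/k}\,\Lambda^2\sigma\big(\sqrt p\,\sigma+e^{-c_0L}\big).
\]
\end{lem}

\begin{proof}
As $\Theta$ and $\Xi_{2L+1}(1)$ are Hermitian, it suffices to prove the expansion for $\cS\widetilde G$.

\emph{Bias.} Let $|z|\le2^\beta$. For $|h|>k$ we have $|z|^{j(h)}\le(2|h|/k)^\beta$, so (\ref{e.acf}) gives $\|F(z)-f\|\le Ck^{-\beta}$. Since $\|I-\eta f\|\le1-2c_0$, it follows that $\|I-\eta F(z)\|\le1-c_0$ and $\|F(z)^{-1}-\Theta\|\le Ck^{-\beta}$. Put $\Pi=(I-\eta F)^L$. By independence of the coupled folds,
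\[
P:=E\widetilde A_L=E\widetilde A_L'=(I-\Pi)F^{-1},\qquad\bar G:=E\widetilde G=(I-\Pi^2)F^{-1}.
\]
Both are polynomials in $z$, and both are within $C\epsilon_0$ of $\Theta$ on the disc $|z|\le2^\beta$. By Cauchy's estimate, their coefficients satisfy
\begin{equation}\label{e.coef}
\|P_0-\Theta\|\le C\epsilon_0,\qquad\|P_j\|+\|\bar G_j\|\le C\epsilon_02^{-\beta j}\quad(j\ge1).
\end{equation}
Thus $\|\cS\bar G-\bar G(1)\|\le C\epsilon_02^{-\beta J}\le C(M^{-\beta}+e^{-c_0L})$. The same bound holds for $\|\bar G(1)-\Theta\|$, because $\|F(1)-f\|\le CM^{-\beta}$. Take $\mathcal B=\cS\bar G-\Theta$.

\emph{Pilot estimators.} Now let $z\in\mathcal Z$. If a random vector $y$ is independent of $\widetilde F_l$, conditioning on $y$ and (\ref{e.sigma}) give
\begin{equation}\label{e.step}
\|(I-\eta\widetilde F_l)y\|_4\le(1-c_0+\sqrt p\,\sigma)\|y\|_4 ,
\end{equation}
and likewise for row vectors. Hence $\|\widetilde A'_lb\|_4\le\Lambda$ and $\|a^H\widetilde A_l\|_4\le\Lambda$ for all $l\le L$. Let $\Delta=\widetilde A_L-P$ and $\Delta'=\widetilde A'_L-P$. The recursion (\ref{e.rec}) gives
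\[
\Delta'=-\eta\sum_{l=1}^L(I-\eta F)^{L-l}\,\Xi_{L+l}\,\widetilde A'_{l-1}.
\]
Conditioning on $\widetilde A'_{l-1}$ in each term, we obtain $\|a^H\Delta'b\|_4\le C\sigma\Lambda$, and so $\|\Delta'b\|_4\le C\sqrt p\,\sigma\Lambda$. In the same way, $\|a^H\Delta b\|_4\le C\sigma\Lambda$ and $\|a^H\Delta\|_4\le C\sqrt p\,\sigma\Lambda$.

\emph{Remainder.} With $\Xi=\Xi_{2L+1}$ we have the identity
\[
\widetilde G-\bar G+P\Xi P=\Delta\Pi+\Pi\Delta'-\Delta F\Delta'-\Delta\Xi\widetilde A'_L-P\Xi\Delta' .
\]
The matrices $\Delta$, $\Delta'$ and $\Xi$ are independent. Evaluated between $a^H$ and $b$, the first two terms on the right have $L^4$ norm at most $C\sigma\Lambda e^{-c_0L}$. Conditioning on $\Delta$ bounds the third by $C\sigma\Lambda\|a^H\Delta\|_4$. Conditioning on $(\Delta,\Delta')$ bounds the last two by $\sigma\|a^H\Delta\|_4\Lambda$ and $C\sigma\|\Delta'b\|_4$. Together with (\ref{e.S}), this gives the second part of the bound on $\mathcal E$. Finally,
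\[
\cS(P\Xi P)-\Theta\Xi(1)\Theta=\sum_{j\le J}\Big(\sum_{j_1+j_2\le J-j}P_{j_1}\Xi_{2L+1,j}P_{j_2}-\Theta\,\Xi_{2L+1,j}\,\Theta\Big).
\]
By (\ref{e.level}) and (\ref{e.coef}), the $j$th summand contributes at most $C\epsilon_0\sqrt{2^jk/\ell}$. The sum over $j$ is at most $C\epsilon_0\sqrt{M/\ell}$.
\end{proof}

\subsection{Error bound for the coupling}

\begin{lem}\label{l.couple}
Suppose that $\Lambda(1+\sqrt p\,\sigma)\le n^{1/200}$. For any set of at most $\sqrt n$ frequencies there is an event $E_n$, with $P(E_n)\to1$, on which
\[
\max_{i,u,v,\omega}|\widehat\Theta^{[i]}_{u,v}(\omega)-\widetilde\Theta^{[i]}_{u,v}(\omega)|\le n^{-1/20}\sqrt{M/n}.
\]
\end{lem}

\begin{proof}
Since $\sigma\ge n^{-1/2}$, the assumption gives $p\le n^{1.01}$ and $p\sigma\le n^{0.51}$. Also $g=n^{1-o(1)}$. Let $D_l=\widehat F_l-\widetilde F_l$ and $\epsilon=n^{-1.35}$. By (\ref{e.sigma}), $\|D_l\|$ has $L^4$ norm at most $n^{-1.49+o(1)}$. There are at most $n^{1/2+o(1)}$ combinations of a fold, a frequency and a point of $\mathcal Z$. By Markov's inequality, all of them satisfy $\|D_l\|\le\epsilon$ with probability $1-n^{-0.06+o(1)}$.

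Put $F_l^\circ=\widetilde F_l+D_l\mathbf 1\{\|D_l\|\le\epsilon\}$, and define $A_l^\circ$, $A_l'^\circ$ and $G^\circ$ from these matrices by (\ref{e.rec}) and (\ref{e.G}). On the event just described, $G^\circ=\widehat G$ on $\mathcal Z$. The folds enter the recursions in temporal order, and $\widetilde F_l$ is independent of all earlier folds. So (\ref{e.step}) holds for $F_l^\circ$ and any $y$ determined by earlier folds, with the factor increased by $\epsilon\le c_0/2$. The factor is then at most $\mu$. In particular, $\|A_l'^\circ e_v\|_4\le\Lambda$. From
\[
A_l'^\circ-\widetilde A_l'=(I-\eta F^\circ_{L+l})(A_{l-1}'^\circ-\widetilde A_{l-1}')-\eta(F_{L+l}^\circ-\widetilde F_{L+l})\widetilde A'_{l-1}
\]
we get $\|(A_L'^\circ-\widetilde A'_L)e_v\|_4\le\epsilon\Lambda^2$. The same bounds hold for the rows of $A_L^\circ$ and $A_L^\circ-\widetilde A_L$. Dropping the indices $L$ and $2L+1$, we have
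\[
G^\circ-\widetilde G=(A^\circ-\widetilde A)(I-F^\circ A'^\circ)+(I-\widetilde AF^\circ)(A'^\circ-\widetilde A')-\widetilde A(F^\circ-\widetilde F)\widetilde A' .
\]
The rows of $I-\widetilde AF^\circ$ and the columns of $I-F^\circ A'^\circ$ have $L^4$ norm at most $C\Lambda(1+\sqrt p\,\sigma)$.

Over all batches, frequencies and $z\in\mathcal Z$, the last display involves at most $n^{1.51+o(1)}$ rows and columns. By Markov's inequality, with probability tending to one, none of them exceeds its $L^4$ bound by more than a factor $n^{0.38}$. In that case every entry of $G^\circ-\widetilde G$ is at most
\[
Cn^{0.76}\epsilon\Lambda^3(1+\sqrt p\,\sigma)\le Cn^{-0.575}.
\]
The claim follows from (\ref{e.S}).
\end{proof}

\section{Proofs of Main Results}

Suppose that $p=O(n/\log^9n)$ and $L=kN$. Then $\sigma^2\asymp k^3N^2/\ell$ and $p/\ell\le CN^{-5}$. Hence $\sqrt p\,\sigma\to0$ and $\Lambda\le C$, so that Lemma \ref{l.couple} applies. Moreover, $e^{-c_0L}\le n^{-c_0k}$ and
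\[
\sqrt{\ell/k}\,\sqrt p\,\sigma^2\le Ck^{5/2}N^{-1/2}\to0 .
\]
In Lemma \ref{l.exp} we therefore have $\|a^H\mathcal Eb\|_4=o(\sqrt{M/\ell})$. Using also (\ref{e.level}), we find that for each coordinate $\theta$ the i.i.d.\ variables $\xi_i=\widetilde\theta^{[i]}-E\widetilde\theta^{[i]}$ satisfy
\begin{equation}\label{e.batch}
|E\widetilde\theta^{[i]}-\theta|\le CM^{-\beta},\qquad\|\xi_i\|_4\le C\sqrt{M/\ell}.
\end{equation}
Let $Z=\widetilde\Theta^{[i]}-E\widetilde\Theta^{[i]}$, which is Hermitian. Under Assumption \ref{a.rate}, Lemma \ref{l.cov} yields
\begin{equation}\label{e.wish}
EZ_{u,v}Z_{u',v'}=\frac{2M}\ell\{\Theta_{u,v'}\Theta_{u',v}+o(1)\}.
\end{equation}
Thus $\Re Z_{u,v}$ and $\Im Z_{u,v}$ have variances $(M/\ell)\{\Theta_{u,u}\Theta_{v,v}\pm\Re(\Theta_{u,v}^2)+o(1)\}$. For $u\ne v$ we have $\Theta_{u,u}\Theta_{v,v}-|\Theta_{u,v}|^2\ge K^{-4}$. Every coordinate therefore satisfies
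\begin{equation}\label{e.var}
E\xi_i^2\ge cM/\ell .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t.clt}]
The bias in (\ref{e.batch}) and the coupling error are $o(\sqrt{M/n})$. Along any subsequence, pass to a further one on which $\Theta_{u,u}$, $\Theta_{v,v}$ and $\Theta_{u,v}$ converge. As $B\to\infty$, Lyapunov's theorem applies by (\ref{e.batch}). It shows that these three entries of $\sqrt{n/M}(\widehat\Theta-\Theta)$ converge jointly to centered Gaussian variables with $EY_{u,v}Y_{u',v'}=2\Theta_{u,v'}\Theta_{u',v}$ and $Y_{v,u}=\overline{Y_{u,v}}$.

Rescale the two components so that $\Theta_{u,u}=\Theta_{v,v}=1$, and write $\rho=-\Theta_{u,v}$. By the delta method, $\sqrt{n/M}(\widehat\rho_{u,v}-\rho_{u,v})$ converges to $\zeta=-Y_{u,v}-\rho(Y_{u,u}+Y_{v,v})/2$. Here
\[
E|\zeta|^2=(1-|\rho|^2)(2-|\rho|^2),\qquad E\zeta^2=-\rho^2(1-|\rho|^2).
\]
These identities say that $(\Re\zeta,\Im\zeta)$ has covariance matrix $V$. It is nonsingular, since $1-|\rho|^2\ge K^{-6}$.
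\end{proof}

\begin{proof}[Proof of Theorem \ref{t.tail}]
We use Theorem 2.3 of \citet{JSW}. For i.i.d.\ centered $\xi_1,\ldots,\xi_B$ with $\kappa_3=E|\xi_1|^3/(E\xi_1^2)^{3/2}$, it states that
\[
\Big|P\Big(\sum\xi_i\ge x\big(\textstyle\sum\xi_i^2\big)^{1/2}\Big)\Big/\bar\Phi(x)-1\Big|\le A(1+x)^3\kappa_3B^{-1/2}
\]
for $0\le x\le B^{1/6}\kappa_3^{-1/3}$, with an absolute constant $A$. By (\ref{e.batch}) and (\ref{e.var}), $\kappa_3\le C$. As $B=N^4$, the right side is $o(1)$ for $x\le3\sqrt{\log n}$.

Let $E_n$ be the event in Lemma \ref{l.couple}, $\tau^2=E\xi_1^2$ and $y_i=\widehat\theta^{[i]}-\theta$. On $E_n$ we have $|y_i-\xi_i|\le r_n$ with a deterministic $r_n$. By Assumption \ref{a.rate}, $\gamma_n=\sqrt{2B}\,r_n/\tau=o(N^{-1/2})$. The inequality $\sqrt B|\widehat\theta-\theta|/\widehat s\ge x$ implies
\[
\Big|\sum y_i\Big|\ge x'\Big(\sum y_i^2\Big)^{1/2},\qquad x'=x(1+x^2/B)^{-1/2}.
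\]
If in addition $\sum\xi_i^2\ge B\tau^2/2$, then on $E_n$
\[
\Big|\sum\xi_i\Big|\Big/\Big(\sum\xi_i^2\Big)^{1/2}\ge x'(1-\gamma_nB^{-1/2})-\gamma_n=x-o(N^{-1/2}).
\]
A shift of this size changes $\bar\Phi(x)$ by a factor $1+o(1)$. Finally, the bound $e^{-y}\le1-y+y^2/2$ for $y\ge0$ gives
\[
P\Big(\sum\xi_i^2<B\tau^2/2\Big)\le\exp\{-B\tau^4/(8E\xi_1^4)\}\le e^{-cN^4},
\]
which is negligible compared with $\bar\Phi(3\sqrt{\log n})$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t.single} and \ref{t.mult}]
Under $H_0^{(u,v)}$, the true vector of coordinates lies in $\mathcal N_\delta$. Hence $T^{(u,v)}$ is at most the maximum of $4d$ of the statistics in Theorem \ref{t.tail}. For $t\in[n^{-3},1]$, the solution of $8d\bar\Phi(x)=t$ lies in $[0,3\sqrt{\log n}]$. So, uniformly in $t\in[0,1]$ and in the true hypotheses,
\[
P(\{\pi^{(u,v)}\le t\}\cap E_n)\le(1+o(1))\,t .
\]
This gives Theorem \ref{t.single}(i), and the family-wise bound follows by summation. Procedure (\ref{e.BY}) has false discovery rate at most $\alpha$ under any dependence, provided that the null p-values satisfy $P(\pi\le t)\le t$ \citep[Theorem 1.3]{BY}. Set all p-values to one outside $E_n$, and rescale them and $\alpha$ by $1+o(1)$. This gives the bound $(1+o(1))\alpha+P(E_n^c)$.

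For the power, fix a frequency at which $|\rho_{u,v}|$ is largest. By (\ref{e.batch}), Lemma \ref{l.couple} and Chebyshev's inequality, with probability tending to one, its four coordinates satisfy $|\widehat\theta_j-\theta_j|\le\sqrt{M\log n/n}$ and $\widehat s_j^{\,2}\le CM/\ell$. If $T^{(u,v)}<3\sqrt{\log n}$, some point of $\mathcal N_\delta$ is then within $C'\sqrt{M\log n/n}$ of the true vector. As $\rho_{u,v}$ is Lipschitz in these coordinates, this is impossible when the constant in (ii) is large. Hence $8d\bar\Phi(T^{(u,v)})\le8n^{-4}$ and $\pi^{(u,v)}=n^{-3}$. Since $q\le n^2$, both multiple tests reject such a hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.rate}]
Suppose that a coupled batch estimate of a coordinate has variance at most $\tau^2$. By Chebyshev's inequality, a group mean deviates from its expectation by more than $2e^4\tau\sqrt{N/B}$ with probability at most $(2e^4)^{-2}$. The median does so with probability at most $2^N(2e^4)^{-N}\le n^{-4}$. Whenever Lemma \ref{l.couple} applies, there are $p^2\lfloor\sqrt n\rfloor\le n^{2.52}$ coordinates on the grid. Medians are Lipschitz in the maximum norm, and $\Theta$ is Lipschitz in $\omega$. So, with probability tending to one,
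\begin{equation}\label{e.mom}
\max_{u,v}\sup_\omega|\check\Theta_{u,v}-\Theta_{u,v}|\le C\big(\tau\sqrt{N/B}+M^{-\beta}+e^{-c_0L}+\sqrt{M/n}\big).
\end{equation}
The same bound, with a larger constant, holds for $\mathrm{Err}$. This follows from the Lipschitz property when the right side is small, and from $\mathrm{Err}\le2$ otherwise. In case (i), $\tau\le C\sqrt{M/\ell}$ by (\ref{e.batch}), and the claim follows.

In case (ii) the claim is trivial if $L=0$. Otherwise $L\le\log n\le\lambda_n$ and $\sigma^2\le\log^7n/n$, so that $1+\sqrt p\,\sigma\le\lambda_n^5$. Thus
\[
\Lambda(1+\sqrt p\,\sigma)\le L\lambda_n^{5L}\le\lambda_n^{6L}\le n^{1/200},
\]
and Lemma \ref{l.couple} applies. By Lemma \ref{l.exp}, $\tau\le\sqrt M\,n^{-0.49+o(1)}\le n^{-1/3}$. Also $M^{-\beta}\le n^{-1/3}$. The right side of (\ref{e.mom}) is therefore at most $C(n^{-1/3}+e^{-c_0L})$, which gives (ii).
\end{proof}

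\begin{proof}[Proof of Theorem \ref{t.lower}]
The two components will be connected by a chain of hidden directions. We show that the sign of this chain cannot be detected. Put
\[
r=p/n,\qquad\nu=\max\{2,\lceil4\log n/\log r\rceil\},\qquad m=\lfloor(p-2)/\nu\rfloor,\qquad\gamma=\sqrt{n/m}.
\]
Since $\nu\le\log n\le r^{1/4}$, we have $\gamma\le\sqrt2\,r^{-3/8}$ and $\nu\gamma\to0$.

\emph{The models.} Let $s=\pm1$ and $a_1,\ldots,a_\nu\in\R^m$. One observation consists of
\[
x_1=\xi_0,\qquad x_2=s\xi_\nu,\qquad Y_j=a_j(\xi_{j-1}+\xi_j)+\zeta_j\in\R^m\quad(1\le j\le\nu),
\]
where all $\xi_j$ and $\zeta_j$ are independent and standard normal. Any remaining components are independent standard normal and can be ignored.

Suppose first that $|a_j|=1$ for all $j$. The vector $(x_1,a_1^\top Y_1,\ldots,a_\nu^\top Y_\nu,sx_2)$ has a tridiagonal covariance matrix $\Sigma_0$, with diagonal $(1,3,\ldots,3,1)$ and off-diagonal entries $1$. The orthogonal directions are independent of it and have unit variance. The quadratic form of $\Sigma_0$ is $\sum_{j=0}^\nu(y_j+y_{j+1})^2+\sum_{j=1}^\nu y_j^2$, so its eigenvalues lie in $[1/3,5]$. The corner entry of $\Sigma_0^{-1}$ has modulus $1/\det\Sigma_0$, which is at least $3^{-\nu}$ by Hadamard's inequality. Hence
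\[
\Theta_{1,1}=\Theta_{2,2}=\vartheta\le3,\qquad\Theta_{1,2}=st\vartheta,\qquad 3^{-\nu-1}\le|t|<1,
\]
where $\vartheta$ and $t$ do not depend on $s$ or on the $a_j$.

Now replace $x_2$ by $x_2+tx_1$. The new precision matrix has $\Theta_{1,2}=(s-1)t\vartheta$, $\Theta_{2,2}=\vartheta$ and $\Theta_{1,1}\le4\vartheta$. So $\rho_{1,2}=0$ for $s=1$, whereas $|\rho_{1,2}|\ge|t|\ge\delta^*$ for $s=-1$. The new covariance matrix has eigenvalues in $[1/12,20]$. Also $\delta_0\le\sqrt{40}\cdot105^{1/8}<12$, so both assumptions hold. The transformation is the same for both signs. It therefore suffices to show that, before the transformation and with independent uniform $a_j$ on the sphere, the laws of $n$ observations under $s=1$ and $s=-1$ are at total variation distance $o(1)$.

We may take $a_j\sim\mathcal N(0,I_m/m)$ instead. Indeed, with probability tending to one all $|a_j|\le2$. Normalizing the $a_j$ then changes the covariance matrix by at most $C\{\sum_j(|a_j|^2-1)^2\}^{1/2}$ in Frobenius norm. By Pinsker's inequality, the laws of $n$ observations change by at most $C\sqrt{n\nu/m}+o(1)=o(1)$.

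\emph{The likelihood.} Collect the $n$ observations, so that now $\xi_j\in\R^n$ and $Y_j\in\R^{m\times n}$. Given all $\xi_j$, the $Y_j$ are independent. The rows of $Y_j$ are i.i.d.\ $\mathcal N(0,I_n+ww^\top/m)$ with $w=\xi_{j-1}+\xi_j$. Relative to the standard normal law, $Y_j$ has density $e^{h_j(w)}$, where
\[
h_j(w)=\frac m2\psi\Big(\frac{|w|^2}m\Big)+\frac{w^\top U_jw}{2(1+|w|^2/m)},
\]
\[
\psi(x)=\frac x{1+x}-\log(1+x),\qquad U_j=\frac{Y_j^\top Y_j}m-I_n .
\]
We have $P(|\xi_j|^2>2n)\le e^{-n/8}$. The singular values of an $m\times n$ standard Gaussian matrix lie within $2\sqrt n$ of $\sqrt m$ with probability at least $1-2e^{-n/2}$ \citep{DS}. So, for an absolute $C_2$ and under both signs, the event
\[
\mathcal G=\{|\xi_j|^2\le2n\text{ for }0\le j\le\nu,\ \ \|U_j\|\le C_2\gamma\text{ for }1\le j\le\nu\}
\]
has probability tending to one.

Fix $Y_1,\ldots,Y_\nu$ with all $\|U_j\|\le C_2\gamma$. Note that $|\psi(x)|\le x^2$, $|\psi'(x)|\le x$ and $|\psi''(x)|\le1$ for $x\ge0$. On $|w|^2\le9n$ it follows that $|h_j|\le C\gamma n$, $|\nabla h_j|\le C\gamma\sqrt n$ and $\|\nabla^2h_j\|\le C\gamma$. Let $\chi$ be a fixed smooth function that equals one on $[0,8]$ and zero on $[9,\infty)$. Then $h^\circ_j(w)=\chi(|w|^2/n)h_j(w)$ is even, and on all of $\R^n$
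\begin{equation}\label{e.hess}
|h_j^\circ|\le C\gamma n,\qquad\|\nabla^2h_j^\circ\|\le\gamma':=C_3\gamma .
\end{equation}

\emph{Decay along the chain.} With $\xi\sim\mathcal N(0,I_n)$, define
\[
\phi_1(x,y)=h_1^\circ(x+y),\qquad\phi_{j+1}(x,y)=\log E\exp\{\phi_j(x,\xi)+h^\circ_{j+1}(\xi+y)\}.
\]
We claim that, everywhere,
\begin{equation}\label{e.decay}
\|\nabla_y^2\phi_j\|\le2\gamma',\qquad\|\nabla_x\nabla_y\phi_j\|\le(2\gamma')^j .
\end{equation}
For $j=1$ this follows from (\ref{e.hess}). Assume it for $j$, and tilt the law of $\xi$ by the exponential in the definition of $\phi_{j+1}$. The negative logarithm of the tilted density has Hessian at least $(1-3\gamma')I\ge I/2$. By the inequality of \citet{BL}, $\operatorname{Var}\varphi(\xi)\le2E|\nabla\varphi(\xi)|^2$ under this law, for smooth $\varphi$. Differentiation gives
\begin{align*}
\nabla_y^2\phi_{j+1}&=E\nabla^2h^\circ_{j+1}(\xi+y)+\operatorname{Cov}\big(\nabla h^\circ_{j+1}(\xi+y)\big),\\
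\nabla_x\nabla_y\phi_{j+1}&=\operatorname{Cov}\big(\nabla_x\phi_j(x,\xi),\nabla h^\circ_{j+1}(\xi+y)\big).
\end{align*}
Their norms are at most $\gamma'+2\gamma'^2\le2\gamma'$ and $2(2\gamma')^j\gamma'$. This proves (\ref{e.decay}).

Since the $h_j^\circ$ are even, $\phi_\nu(0,y)=\phi_\nu(0,-y)$. Also $2\gamma'\le r^{-1/3}$. For $|x|^2,|y|^2\le2n$, (\ref{e.decay}) therefore gives
\begin{equation}\label{e.sign}
|\phi_\nu(x,y)-\phi_\nu(x,-y)|\le4n(2\gamma')^\nu\le4n^{-1/3}.
\end{equation}

\emph{Conclusion.} Let $q_s(x,y,Y)$ be the density, relative to the standard normal law, of the data on the event $\mathcal G$ under sign $s$. It is bounded by the full density and has integral $1-o(1)$. It vanishes unless $|x|^2,|y|^2\le2n$ and all $\|U_j\|\le C_2\gamma$. On that set, $q_s$ is the integral defining $e^{\phi_\nu(x,sy)}$, restricted to $|\xi_j|^2\le2n$ for $0<j<\nu$, because $h_j=h_j^\circ$ there. By (\ref{e.hess}), the omitted part is at most $\nu e^{C\nu\gamma n-n/8}$, while the whole integral is at least $e^{-C\nu\gamma n}$. Since $\nu\gamma\to0$, we get $q_s=(1-o(1))e^{\phi_\nu(x,sy)}$ uniformly. By (\ref{e.sign}), $q_1/q_{-1}\to1$ uniformly on this set. Hence $\min(q_1,q_{-1})$ has integral $1-o(1)$, and the total variation distance tends to zero.
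\end{proof}

\begin{proof}[Proof of Corollary \ref{c.mix}]
For a process $Y$ and a real unit vector $x$, write $\mathcal M_Y(x)=n_0^{-1}\sum_{t\le n_0}|x^\top Y_t|$. Suppose that $Y$ is centered, stationary and i.i.d.\ along each residue class modulo $m$, with $\|x^\top Y_t\|_2\le y$ for all such $x$. Apply symmetrization and the contraction principle \citep[Theorem 4.12]{LT} in each class. This gives
\[
E\sup_x|\mathcal M_Y(x)-E\mathcal M_Y(x)|\le4y\sqrt{pm/n_0}.
\]
Let $m_0=\lceil\sqrt{n_0/p}\,\rceil$, which tends to infinity. We use the bound for $S^{(m_0)}$ and for the differences $S^{(2m)}-S^{(m)}$, $m=2^jm_0$, for which $y\le Cm^{-2}$ by (\ref{e.mdep}). The triangle inequality yields
\[
E\sup_x\big|\mathcal M_S(x)-E|x^\top S_0|\big|\le C\sqrt{pm_0/n_0}+C\sum_{j\ge0}(2^jm_0)^{-3/2}\to0 .
\]
Since $\|x^\top S_0\|_2^2\ge1/K$ and $\|x^\top S_0\|_8\le K$, H\"older's inequality gives $c\le E|x^\top S_0|\le K$. So, with probability tending to one, $c\le\mathcal M_S\le C$ on the unit sphere. Then $\kappa\le C$ in (\ref{e.W}), and the singular values of $T=WH$ lie in $[c,C]$. Outside this event, replace $W$ by $H^{-1}$ for the purpose of the proof.

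For fixed $T$, the process $TS_t=WX_t$ satisfies Assumptions \ref{a.dep} and \ref{a.eig} with a constant depending only on $K$. Let $\Theta'$ be its inverse spectral density and $a_u=We_u/|We_u|$. Then
\[
\Theta_{u,v}=|We_u|\,|We_v|\;a_u^\top\Theta'a_v .
\]
The scale factors cancel in the partial coherences and in the test statistics. It is thus enough to repeat the proofs with $a_u$ in place of $e_u$.

The coupled folds of $S$ are independent of $W$. So Lemmas \ref{l.cov} and \ref{l.exp} and the bounds (\ref{e.batch}) and (\ref{e.wish}) hold conditionally on $W$. The bound (\ref{e.var}), which Theorem \ref{t.rate}(i) does not use, follows from $|\rho_{u,v}|\le1-1/K$, as does the nonsingularity of $V$. In Lemma \ref{l.couple}, $D_l$ becomes $TD_lT^\top$, whose norm is at most $C\|D_l\|$. Since $W$ is determined before the first gap, (\ref{e.step}) and the rest of that proof are unchanged. All bounds are uniform in $W$, and the claims follow by taking expectations.
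\end{proof}

\end{document}
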